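\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathbb G}\newcommand{\OO}{\mathbb O}
\newcommand{\cK}{\mathcal K}\newcommand{\cD}{\mathcal D}\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\Y}{\mathbf Y}\newcommand{\y}{\mathbf y}\newcommand{\q}{\mathbf q}
\newcommand{\eps}{\varepsilon}\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\re}{Re}
\setlist[enumerate]{label=(\alph*)}

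\begin{document}
\title{\textbf{Non-Hermitian Anderson model on random regular digraphs:\\ the mobility edge at every disorder}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $H=A+V$, where $A$ is the adjacency matrix of a random $d$-regular digraph on $N$ vertices with unimodular edge weights, $d\ge3$ is fixed, and $V$ is a bounded i.i.d.\ complex potential. Let $\Phi(w)=d\min_{0\le p\le2}\E|V_1-w|^{-p}$. Where $\Phi>1$, we prove that all eigenvectors are completely delocalized, away from the atoms of the potential. Where $\Phi<1$, almost all eigenvectors are exponentially localized, provided the potential has a bounded density and the weights are random signs or phases. This gives the exact mobility edge for every such degree and every disorder strength. For a uniform real potential no weights are needed, and the threshold coincides with Anderson's upper limit estimate.
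\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

A random potential can turn the extended eigenvectors of a graph into localized ones \cite{And}. The boundary between the two parts of the spectrum is the \emph{mobility edge}, and locating it is a central problem in the theory of disordered systems. Much of what is known concerns the regular tree and its finite counterpart, the random regular graph on $N$ vertices. On a finite graph, a vector $u$ is \emph{localized} if boundedly many vertices carry most of its mass, and \emph{completely delocalized} if $\|u\|_\infty^2\le N^{-1+o(1)}\|u\|_2^2$.

We first recall the Hermitian case. Consider a tree with branching number $K$ and a potential uniform on $[-W/2,W/2]$. Neglecting the real part of the self-energy gives Anderson's ``upper limit''
\begin{equation}\label{eq:upper}
W=2\ee K\log(W/2)
\end{equation}
for the critical disorder \cite{And,AAT}. The self-consistent theory of \cite{AAT} replaces it by an implicit condition with no known closed form. Localization at strong disorder and extended states at weak disorder were proved in \cite{AM} and \cite{Kle}. Nearly complementary criteria in terms of fractional moments of the Green function appear in \cite{AW}. For large degree, the threshold was found asymptotically in \cite{Bap}, and mobility edges were established on the tree \cite{AL} and on random regular graphs \cite{LL}. At fixed degree and weak disorder, quantum ergodicity holds \cite{AS}, and the recent preprint \cite{OAI} obtains GOE statistics.

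Non-Hermitian Anderson models go back to Hatano and Nelson \cite{HN}, who found that asymmetric hopping creates a transition even in one dimension. See \cite{GK} for the rigorous analysis of the spectrum and \cite{FZ} for the limit of one-way hopping. Transitions have been observed numerically for complex potentials in three dimensions \cite{HS}, and localization on directed random regular graphs with diagonal disorder was studied numerically in \cite{KTO}. For sparse digraphs, the cavity method \cite{RP,MNR} predicts that the boundary of the spectrum is given by $d\,\E|V_1-w|^{-2}=1$ \cite{NM}, and it describes the eigenvectors at this boundary \cite{MN}. This second moment is infinite wherever the potential has a positive density, so it cannot detect a transition there.

Rigorous delocalization results are available for dense non-Hermitian matrices \cite{RV,AEK} and for Erd\H os--R\'enyi digraphs of roughly logarithmic or larger degree \cite{AT,HK}. For regular digraphs of fixed degree without a potential, a local law for the singular values was proved in \cite{AD} and the oriented Kesten--McKay law in \cite{HH}. We know of no earlier proof of a delocalized phase for these digraphs with a random potential, even at weak disorder.

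In this paper we determine the mobility edge of $H=A+V$ on the random $d$-regular digraph. It is the level set $\{\Phi=1\}$ of the explicit function in \eqref{eq:Phi}. The degree need not be large, and the disorder need be neither weak nor strong. The formula has a simple interpretation. An eigenvector centred at $x$ has, at a vertex with a path to $x$, an amplitude equal in modulus to the product of $|w-V_y|^{-1}$ along the path. Its squared norm is thus a directed polymer partition function on a tree. The minimum over $p$ in \eqref{eq:Phi} reflects the freezing transition of this polymer \cite{DS}.

The harder direction is delocalization, since near the mobility edge there is no explicit solution around which to perturb. We work with Girko's Hermitization \cite{Gir} at an imaginary spectral parameter $\mathrm i\eta$, as in \cite{AEK}. A $2\times2$ Schur complement expresses its diagonal resolvent entries as $T/(|V_x-w|^2+ST)$, where $S$ is a sum over incoming edges and $T$ is a sum over outgoing edges. This representation and the equality of the traces of the two diagonal blocks are used in \cite[Section 3.1]{AT}; see also \cite{RP}. At bounded degree, $S$ and $T$ remain random, and the self-consistent equation is an equation for two probability laws.

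We do not prove that this equation is stable. Instead, we cut a polylogarithmic number of edges and make the loose ends absorbing, like leads in scattering theory \cite{KS}. Local resampling, a method used for regular graphs of fixed degree in \cite{BHY}, shows that the empirical laws of the Green function at the loose ends solve the equation asymptotically. If $\Phi>1$, the exact solutions form a tight family, because their degenerate limits are unstable. A continuity argument transfers this tightness to the graph, down to $\eta=(\log N)^C/N$. Finally, one large coordinate of an eigenvector forces a binary tree of large coordinates, which is extremely unlikely.

For localization we combine fractional moments \cite{AM} with the cycle expansion of the characteristic polynomial. The latter was used to study the spectrum outside the bulk in \cite{BCG,Cos,CLZ}.

\section{Main results}

Fix an integer $d\ge3$ and a compactly supported probability measure $\mu$ on $\C$.

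\begin{defi}[The model]
Give each vertex of $[N]=\{1,\dots,N\}$ exactly $d$ out-stubs and $d$ in-stubs, and write $x(s)$ for the vertex of a stub $s$. Let $\G$ be a uniform perfect matching of out-stubs to in-stubs. A matched pair $(s,t)$ is an edge from $x(s)$ to $x(t)$. Let $V=\diag(V_x)$ be independent of $\G$, with i.i.d.\ entries of law $\mu$. Let $\xi_{st}$ be weights of modulus one, independent of $(\G,V)$. We set
\[
H=A+V,\qquad A_{xy}=\sum_{(s,t)\in\G:\ x(s)=x,\ x(t)=y}\xi_{st}.
\]
\end{defi}

The choice $\xi\equiv1$ gives the usual adjacency matrix. With probability bounded away from zero, $\G$ has no loops or multiple edges, and it is then a uniform simple $d$-regular digraph. Hence Theorems \ref{thm:deloc} and \ref{thm:loc} hold for that model too. Define
\begin{equation}\label{eq:Phi}
M_p(w)=\int\frac{\mu(\mathrm dv)}{|v-w|^p},\qquad \Phi(w)=d\min_{0\le p\le2}M_p(w),\qquad \cD=\{\Phi>1\},\qquad \cL=\{\Phi<1\},
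\end{equation}
with $M_0=1$. By Fatou's lemma, $M_p(w)$ is jointly lower semicontinuous. So the minimum is attained, and $\cD$ is a bounded open set.

\subsection{The two phases}

\begin{thm}[Delocalization]\label{thm:deloc}
Let the weights be arbitrary, and let $\cK\subset\cD$ be a compact set containing no atom of $\mu$. There is a constant $C$ such that, with probability $1-o(1)$, every left or right eigenvector $u$ of $H$ with eigenvalue in $\cK$ satisfies
\[
\|u\|_\infty^2\le\frac{(\log N)^C}{N}\|u\|_2^2 .
\]
\end{thm}

The proof is completed in Section \ref{sec:pfdeloc}. It needs no regularity of $\mu$, so Bernoulli potentials are included. For localization we assume that, for some $\kappa\in(0,2]$,
\begin{equation}\label{eq:holder}
\mu(\{v:|v-z|\le\delta\})\le C\delta^\kappa\qquad\text{for all }z\in\C,\ \delta>0 .
\end{equation}
Then $M_p$ is finite and continuous for $p<\kappa$, and
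\[
\cL_\kappa=\{w: dM_p(w)<1\text{ for some }p\in(0,\kappa)\}
\]
is open. If $\mu$ has a bounded density on $\C$, we may take $\kappa=2$, and $\cL_2=\cL$ by dominated convergence.

We call an eigenvalue $\lambda$ \emph{$(c,C)$-localized} if it is algebraically simple and there is a vertex $x$ such that its left and its right eigenvector both satisfy
\[
|\lambda-V_x|\le N^{-1/\kappa-c},\qquad \sum_y\ee^{c\dist(x,y)}|u_y|^2\le C|u_x|^2 .
\]

\begin{thm}[Localization]\label{thm:loc}
Assume \eqref{eq:holder}. Suppose that the weights are independent and centred, or that $\kappa\le1$.
\begin{enumerate}
\item For continuous $f$ with compact support in $\cL_\kappa$, we have $N^{-1}\sum_\lambda f(\lambda)\to\int f\,\mathrm d\mu$ in probability.
\item For each compact $\cK\subset\cL_\kappa$ there is $c>0$ with the following property. For each $\eps>0$ there is $C$ such that, for large $N$, the expected number of eigenvalues in $\cK$ which are not $(c,C)$-localized is at most $\eps N$.
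\end{enumerate}
\end{thm}

We prove this in Section \ref{sec:pfloc}. The next result counts the eigenvalues to which Theorem \ref{thm:deloc} applies. Let $\cD_\delta=\{w:\dist(w,\C\setminus\cD)\ge\delta\}$.

\begin{thm}[Size of the delocalized phase]\label{thm:count}
Let the weights be independent and uniform on the unit circle. Suppose that $\log\Phi(w)\le C\dist(w,\C\setminus\cD)$ on $\cD$. Then
\[
\lim_{\delta\downarrow0}\limsup_{N\to\infty}\big|N^{-1}\E\#\{\lambda\in\cD_\delta\}-\mu(\cD)\big|=0 .
\]
\end{thm}

\begin{cor}[Uniform potential on a disc]\label{cor:disc}
Let the weights be independent uniform phases and let $\mu$ be uniform on $\{|v|\le W\}$. Let $W_c>\sqrt\ee$ solve $W_c^2=2\ee d\log W_c$. If $W>W_c$, then $\cL=\C$. If $W<W_c$, then
\[
\cD=\{|w|<R\},\qquad \cL=\{|w|>R\}
\]
for some $R=R(W)>0$, and $R\to0$ as $W\uparrow W_c$. If moreover $R\ne W$, the proportion of eigenvalues in the delocalized phase, in the sense of Theorem \ref{thm:count}, is $\min\{1,R^2/W^2\}$.
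\end{cor}

Both are proved in Section \ref{sec:pfcount}. In particular, just below $W_c$ each phase contains a positive proportion of the spectrum.

\begin{remark}[Anderson's upper limit]
Let $\xi\equiv1$ and let $\mu$ be uniform on $[-W/2,W/2]$, so $\kappa=1$. On this interval $M_p=\infty$ for $p\ge1$, so $\cL_1$ and $\cL$ agree there. For $p<1$ we have $M_p(w)\le M_p(0)=(W/2)^{-p}/(1-p)$. Thus $\Phi(0)=d$ for $W\le2\ee$, and $\Phi(0)=2\ee d\log(W/2)/W$ otherwise. The equation $\Phi(0)=1$ is precisely \eqref{eq:upper} with $K=d$. Above this threshold, Theorem \ref{thm:loc} applies in the whole plane. Below it, Theorem \ref{thm:deloc} applies near the origin.
\end{remark}

\begin{remark}[Cases not covered]
We make no statement on the critical set $\{\Phi=1\}$ or for $d=2$. For $\xi\equiv1$ and a potential with a density on $\C$, we obtain delocalization in all of $\cD$, but localization only in $\cL_1\subset\cL$.
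\end{remark}

\subsection{Notations}

Constants $c,C>0$ do not depend on $N$. An event has \emph{very high probability} if its complement has probability $O(N^{-\nu})$ for every $\nu>0$. Eigenvalues are counted with algebraic multiplicity. Graph distances ignore orientations. We write $(n)_j=n(n-1)\cdots(n-j+1)$, and $\|\cdot\|$ denotes the Euclidean or operator norm.

\section{Preliminaries}\label{sec:prelim}

In Sections \ref{sec:prelim}, \ref{sec:herm} and \ref{sec:pfprelim}, the set $\cK$ is as in Theorem \ref{thm:deloc}, $w\in\cK$, and $\eta\in(0,1]$ unless stated otherwise. We condition on the weights; all estimates are uniform in them. Set
\[
\Lambda=d+\max\{|v-w|:v\in\operatorname{supp}\mu,\ w\in\cK\}.
\]

\subsection{Open graphs and their Hermitization}

An \emph{open graph} $\OO$ is a set $U\subset[N]$ with a partial matching of the out-stubs at $U$ to the in-stubs at $U$. Unmatched stubs are \emph{free}. There are equally many of either type. For $X\subset U$, let $\OO\setminus X$ be the open graph induced on $U\setminus X$. Its free stubs that were matched to $X$ are called \emph{slots}.

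Let $B=A+V-w$ be the $U\times U$ matrix built from the edges of $\OO$. We index the two summands of $\C^U\oplus\C^U$ by $x$ and $\hat x$. Let $E$ have one column for each free stub $s$, equal to $e_{x(s)}$ for an in-stub and to $e_{\widehat{x(s)}}$ for an out-stub. Define
\[
L=\eta+EE^*+\begin{pmatrix}0&-B^*\\B&0\end{pmatrix},\qquad G=L^{-1},\qquad \Gamma=E^*GE .
\]
Without free stubs, $\mathrm iG$ is unitarily equivalent to the resolvent of the usual Hermitization at $\mathrm i\eta$. The matrix $\eta+EE^*=\diag(D_1,D_2)$ is diagonal, and the diagonal blocks of $G$ are
\begin{equation}\label{eq:blocks}
(D_1+B^*D_2^{-1}B)^{-1},\qquad (D_2+BD_1^{-1}B^*)^{-1}.
\end{equation}
Hence $a_x=G_{xx}$, $b_x=G_{\hat x\hat x}$ and $g_s=\Gamma_{ss}$ are positive. Reversing all edges replaces $B$ by $B^T$ and swaps the two types of stubs. By \eqref{eq:blocks}, this \emph{reversal} exchanges $a_x$ with $b_x$ and preserves each $g_s$.

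Let $\Y(\OO)$ be the pair of empirical laws of $g_s$ over the free in-stubs and over the free out-stubs. By the next lemma it lies in the compact space $\mathcal P$ of pairs of probability measures on $[0,1]$. We equip $\mathcal P$ with the sum of the two Wasserstein-1 distances.

\begin{lemma}[Basic bounds]\label{lem:basic}
Let $\OO$ have $k\ge1$ free stubs of each type.
\begin{enumerate}
\item $\|G\|\le\eta^{-1}$, $\|E^*G\|\le\eta^{-1/2}$, $\|\Gamma\|\le1$, and $\eta\|L\|^{-2}\le g_s\le(1+\eta)^{-1}$.
\item $|\sum_x(a_x-b_x)|\le k/\eta$.
\item If $2d|X|\le k$, then $\dist(\Y(\OO),\Y(\OO\setminus X))\le C|X|/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
All bounds in (a) follow from the Ward identity
\begin{equation}\label{eq:ward}
\eta\|G\varphi\|^2+\|E^*G\varphi\|^2=\re\langle G\varphi,\varphi\rangle ,
\end{equation}
where for the last two we take $\varphi$ in the range of $E$. For (b), put $\tilde B=D_2^{-1/2}BD_1^{-1/2}$. By \eqref{eq:blocks}, the identity $\Tr(1+\tilde B^*\tilde B)^{-1}=\Tr(1+\tilde B\tilde B^*)^{-1}$ reads
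\[
\eta\sum_xa_x+\sum_{\text{free in}}g_t=\eta\sum_xb_x+\sum_{\text{free out}}g_s .
\]
For (c), Schur's formula shows that the restriction of $G$ to $U\setminus X$ is the inverse of a matrix which differs from $L(\OO\setminus X)$ only in the rows and columns of the slots. So the two matrices $\Gamma$, restricted to the common free stubs, differ by a matrix of rank at most $2d|X|$ and norm at most $2$. Their diagonals thus differ by at most $4d|X|$ in $\ell^1$. Only $O(|X|)$ free stubs are not common.
\end{proof}

\subsection{States and resistances}

A \emph{state} of $\OO$ consists of $u\in\C^U$ and a number $z_s$ for each stub at $U$, such that $z_t=u_{x(t)}$ for every in-stub $t$ and $z_s=\xi_{st}z_t$ for every edge $(s,t)$. The values at free out-stubs are arbitrary. Its residual and energy are
\[
\rho_x=(V_x-w)u_x+\sum_{s\text{ out-stub at }x}z_s,\qquad \cE=\eta\|u\|^2+\eta^{-1}\|\rho\|^2+\sum_{s\text{ free}}|z_s|^2 .
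\]
Let $\cE_s=\cE-|z_s|^2$ if $s$ is free, and $\cE_s=\cE$ otherwise. The \emph{resistance} $R_s$ is the least constant with $|z_s|^2\le R_s\cE_s$ for all states. Let $\Pi$ be the coordinate projection onto the free in-stubs and set $Q=\Pi-\Gamma$. Then $\|Q\|\le2$.

\begin{lemma}[Resistances and the Green function]\label{lem:res}\leavevmode
\begin{enumerate}
\item For every in-stub $t$ we have $a_{x(t)}\le R_t$.
\item For a free in-stub, $g_t/(1-g_t)\le R_t$. For a free out-stub, $(1-g_s)/g_s\le R_s$.
\item Given a state, let $\zeta_s=z_s$ at free in-stubs and $\zeta_s=-z_s$ at free out-stubs. Then $\|Q\zeta\|^2\le\eta\|u\|^2+\eta^{-1}\|\rho\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(u,v)=Ge_x$ and put $z_s=v_{x(s)}$ at all free out-stubs. Then $\rho=-\eta v$, so $\cE=a_x=u_x$ by \eqref{eq:ward}. This gives (a) and the first part of (b). For a free out-stub $s$ at $x$, do the same with $(u,v)=Ge_{\hat x}$, but put $z_s=v_x-1$ at this one stub. Again $\rho=-\eta v$, and now $|z_s|=1-g_s$ and $\cE_s=g_s-g_s^2$. For (c), note that $L(u,0)=(\eta u,\rho)+E\zeta$ and $E^*(u,0)=\Pi\zeta$. Hence $Q\zeta=E^*G(\eta u,\rho)$, and Lemma \ref{lem:basic}(a) applies.
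\end{proof}

\subsection{Clean stubs}\label{sec:clean}

We fix the parameters
\[
\ell_*=\lceil2\log_2\log N\rceil,\qquad r=(2d)^{2\ell_*},\qquad k=r^7,\qquad \eta_*=r^{10}/N .
\]
Note that $(\log N)^{10}\le r\le(\log N)^C$. Let $\G_k$ be obtained from $\G$ by deleting $k$ uniformly chosen edges. It is uniform among the open graphs on $[N]$ with $k$ free stubs of each type. From now on, $G$, $R_s$ and $\Y$ refer to $\G_k$.

For a deterministic set $X$, let $\cF_X$ be generated by $\G_k\setminus X$, the potential outside $X$, the edges inside $X$ and the set of free stubs at $X$. Uniformity gives the following \emph{resampling property}. Given $\cF_X$, the remaining stubs at $X$ are matched by a uniform injection to free stubs of $\G_k\setminus X$ of the opposite type. Independently, the potential on $X$ is i.i.d.\ with law $\mu$.

\begin{defi}[Clean stubs]
The children of a stub $s$ are the partners of the other matched stubs at $x(s)$. Starting from generation $0$, which is $\{s\}$, this defines successive generations. We call $s$ $\ell$-clean with branch $X$ if the vertices of generations $0,\dots,2\ell-1$ are distinct and form the set $X$, this set spans exactly $|X|-1$ edges, and it carries no free stub except possibly $s$.
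\end{defi}

This event lies in $\cF_X$. On it, the slots of $\G_k\setminus X$ are the stubs of generation $2\ell$ and the partner of $s$, if there is one. For $\ell\le\ell_*$ there are at most $r$ slots, $|X|\le r$, and every $\ell_*$-clean stub is $\ell$-clean.

\begin{lemma}[Most stubs are clean]\label{lem:geom}\leavevmode
\begin{enumerate}
\item With probability $1-o(1)$, every vertex equals $x(t)$ for an edge $(s,t)$ of $\G_k$ with $s$ $\ell_*$-clean.
\item With very high probability, at most $r^9$ stubs and at most $r^2$ free stubs are not $\ell_*$-clean.
\end{enumerate}
\end{lemma}

Let $q=(2\ee)^{-2}(2d)^{-8}$. For $c\in(0,1/4)$, a pair in $\mathcal P$ is \emph{$c$-good} if both measures give mass less than $q$ to $[0,c]\cup[1-c,1]$. This is an open condition.

\begin{prop}[Tail of the resistance]\label{prop:tail}
Fix $c$ and set $m_\ell=18c^{-2}\Lambda^{4\ell}$. Let $N$ be large and $2\le\ell\le\ell_*$. On the event that $s$ is $\ell$-clean with branch $X$ and $\Y(\G_k\setminus X)$ is $c$-good,
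\[
\P(R_s>m_\ell\mid\cF_X)\le2\exp(-2^\ell).
\]
\end{prop}

These two results are proved in Section \ref{sec:pfclean}.

\subsection{The self-consistent equation}\label{sec:rde}

Let $\eta_1,\eta_2\ge0$ and let $\alpha,\beta$ be random variables with values in $(0,\infty)$. Take copies $\alpha_i,\beta_i$ and $\omega=|V_1-w|^2$, all independent, and set
\[
S=\eta_1+\sum_{i=1}^d\beta_i,\qquad T=\eta_2+\sum_{i=1}^d\alpha_i,\qquad a=\frac T{\omega+ST},\qquad b=\frac S{\omega+ST}.
\]
We call $(\alpha,\beta)$ a \emph{solution} if
\begin{equation}\label{eq:rde}
\frac1\alpha\overset{\rm d}=\eta_1+\sum_{i=1}^{d-1}\beta_i+\frac\omega T,\qquad
\frac1\beta\overset{\rm d}=\eta_2+\sum_{i=1}^{d-1}\alpha_i+\frac\omega S .
\end{equation}
In that case $(\alpha/t,t\beta)$ is a solution with parameters $(t\eta_1,\eta_2/t)$, for every $t>0$. To fix this scale, we call a solution \emph{balanced} if $\eta_1=\eta_2\in[0,1]$ and $\E a=\E b$.

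\begin{prop}[Tightness]\label{prop:tight}
The laws of $\alpha$ and $\beta$, over all balanced solutions with $w\in\cK$, form a tight family on $(0,\infty)$.
\end{prop}

This is the only step that uses $\Phi>1$. Its proof is given in Section \ref{sec:pfrde}.

\section{The Hermitization on small scales}\label{sec:herm}

The goal of this section is the following bound.

\begin{thm}[Resistance bound]\label{thm:res}
Let $\eta=\eta_*$. With very high probability, uniformly in $w\in\cK$, every $\ell_*$-clean stub satisfies $R_s\le(\log N)^C$.
\end{thm}

\subsection{Limit points of the empirical laws}

We first show that a good value which $\Y$ approaches with at least polynomially small probability comes from a balanced solution.

\begin{lemma}[Limit points]\label{lem:limit}
Let $\y\in\mathcal P$ be $c$-good and let $\nu>0$. Suppose that, along a sequence $N\to\infty$ with parameters $w_N\in\cK$ and $\eta_N\in[\eta_*,1]$,
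\[
\P(\dist(\Y,\y)\le\delta_N)\ge N^{-\nu}\qquad\text{for some }\delta_N\to0 .
\]
Then $\y$ is the pair of laws of $\alpha/(1+\alpha)$ and $\beta/(1+\beta)$ for a balanced solution.
\end{lemma}

\begin{proof}
We may assume that $w_N\to w$ and $\eta_N\to\eta\in[0,1]$. Let $\tilde\P$ have density proportional to
\[
\exp\big(-(\log N)^2(\dist(\Y,\y)-\delta_N)_+\big)
\]
with respect to $\P$. The normalizing constant is at least $N^{-\nu}$. So events of very high probability remain such under $\tilde\P$, and for each fixed $\eps>0$ the event $\dist(\Y,\y)\le\eps$ has very high $\tilde\P$-probability.

Lemma \ref{lem:basic}(c) has two consequences for sets with $|X|\le r$. First, with very high $\tilde\P$-probability, all $\Y(\G_k\setminus X)$ are $c$-good and within $2\eps$ of $\y$. Second, since $(\log N)^2r/k\to0$, the density is within a uniform factor $1+o(1)$ of an $\cF_X$-measurable function. Therefore
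\begin{equation}\label{eq:tilt}
\tilde\P(\,\cdot\mid\cF_X)=(1+o(1))\,\P(\,\cdot\mid\cF_X).
\end{equation}
Let $\mathcal A$ be either the sure event or the event that $s$ is free. Summing Proposition \ref{prop:tail} over the possible branches gives, for $2\le\ell\le\ell_*$,
\begin{equation}\label{eq:tilttail}
\tilde\P(\mathcal A,\ s\text{ is }\ell_*\text{-clean},\ R_s>m_\ell)\le3\exp(-2^\ell)\tilde\P(\mathcal A)+O(N^{-10}).
\end{equation}

\emph{Step 1: no mass at the endpoints.} Sum \eqref{eq:tilttail} with $\mathcal A=\{s\text{ free}\}$ over the stubs of one type and divide by $k$. By Lemmas \ref{lem:res}(b) and \ref{lem:geom}(b), the first component of $\y$ gives mass at most $3\exp(-2^\ell)$ to $(m_\ell/(1+m_\ell),1]$. The second gives at most this mass to $[0,1/(1+m_\ell))$. Reversal treats the opposite endpoints. So $\y$ is the pair of laws of $\alpha/(1+\alpha)$ and $\beta/(1+\beta)$ for some $(0,\infty)$-valued $\alpha,\beta$.

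\emph{Step 2: the equation.} Let $o$ be a uniformly chosen vertex. By Lemma \ref{lem:geom}(b), with $\tilde\P$-probability $1-o(1)$ it has no loop and no free stub. Let $\Gamma_0$ be the restriction of $\Gamma(\G_k\setminus\{o\})$ to the $2d$ slots. By \eqref{eq:tilt}, up to an error $o(1)$ in total variation, the slots are conditionally a uniform sample, and $V_o$ is independent of them with law $\mu$. Each row of $\Gamma$ has norm at most one, so the off-diagonal entries of $\Gamma_0$ tend to zero in probability. Its diagonal entries converge in law to independent samples from the components of $\y$. By Step 1, $(1-\Gamma_0)^{-1}\Gamma_0$ converges in law to the diagonal matrix with entries $\alpha_i$ at the in-slots and $\beta_i$ at the out-slots.

Let $E_0$ consist of the columns of $E(\G_k\setminus\{o\})$ at the slots. Removing the indices $o,\hat o$ from $L$ leaves $L'=L(\G_k\setminus\{o\})-E_0E_0^*$, and $E_0^*(L')^{-1}E_0=(1-\Gamma_0)^{-1}\Gamma_0$. The index $o$ is coupled to the out-slots and $\hat o$ to the in-slots, through skew-Hermitian entries of modulus one. Hence the Schur complement of $L$ on $\{o,\hat o\}$ converges in law to
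\begin{equation}\label{eq:schur}
\begin{pmatrix}S&-\overline{(V_1-w)}\\V_1-w&T\end{pmatrix},\qquad \eta_1=\eta_2=\eta .
\end{equation}
This matrix is almost surely invertible, so $(a_o,b_o)\to(a,b)$ in law.

Now repeat the argument with $o=x(t)$ for a uniformly chosen free in-stub $t$. By Lemma \ref{lem:geom}(b), $t$ is $\ell_*$-clean with probability $1-o(1)$. The only change in \eqref{eq:schur} is that $\beta_d$ is replaced by $1$. Thus $1/g_t-1$ converges in law to $\eta+\sum_{i<d}\beta_i+\omega/T$. It also converges in law to $1/\alpha$, because $\Y\to\y$. This is the first equation in \eqref{eq:rde}. The second follows by reversal.

\emph{Step 3: balance.} Let $o$ again be a uniform vertex. We use Lemma \ref{lem:res}(a), \eqref{eq:tilttail}, Lemma \ref{lem:geom}(b) and $a_o\le\eta_*^{-1}$. For fixed $\ell\ge2$ they give
\[
\tilde\E[a_o\mathbf 1(a_o>m_\ell)]\le\sum_{j\ge\ell}3m_{j+1}\exp(-2^j)+\frac{3\exp(-2^{\ell_*})+r^9/N}{\eta_*}+o(1).
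\]
The second term tends to zero. So $a_o$ is uniformly integrable, and by reversal so is $b_o$. Lemma \ref{lem:basic}(b) gives $|\tilde\E a_o-\tilde\E b_o|\le k/(N\eta_*)\to0$. Hence $\E a=\E b$.
\end{proof}

\subsection{Bootstrapping}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Let $\chi:[0,1]\to[0,1]$ be Lipschitz, equal to one on $[0,c]\cup[1-c,1]$ and zero on $[2c,1-2c]$. Let $\Theta(\y)$ be the sum of the integrals of $\chi$ against the two components of $\y$. By Proposition \ref{prop:tight}, we can fix $c$ so that $\Theta<q/4$ at every pair coming from a balanced solution. By Lemma \ref{lem:basic}(a), we can also ensure that $\Theta(\Y)=0$ at $\eta=1$.

The set $\mathcal Z=\{q/4\le\Theta\le q/2\}$ is compact and consists of $c$-good pairs. We claim that $\Y\notin\mathcal Z$ with very high probability, uniformly in $w\in\cK$ and $\eta\in[\eta_*,1]$. Otherwise, $\P(\Y\in\mathcal Z)\ge N^{-\nu}$ along some sequence of parameters and weights. Cover $\mathcal Z$ by at most $N$ balls with centres in $\mathcal Z$ and radii tending to zero. One of them contains $\Y$ with probability at least $N^{-\nu-1}$. Along a subsequence its centre converges to some $\y\in\mathcal Z$. Lemma \ref{lem:limit} then gives $\Theta(\y)<q/4$, a contradiction.

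Apply the claim on a grid in $[\eta_*,1]$ of mesh at most $N^{-3}$. Since $\|\partial_\eta G\|\le N^2$, the value $\Theta(\Y)$ changes by $O(1/N)$ between neighbouring grid points. It starts at zero and avoids $[q/4,q/2]$. So $\Theta(\Y)<q/4$ at $\eta_*$ with very high probability. By Lemma \ref{lem:basic}(c), all $\Y(\G_k\setminus X)$ with $|X|\le r$ are then $c$-good. We conclude with Proposition \ref{prop:tail} for $\ell=\ell_*$ and a union bound over $s$, since $2^{\ell_*}\ge(\log N)^2$ and $m_{\ell_*}\le(\log N)^C$.
\end{proof}

\section{Fractional moments of the characteristic polynomial}

For $U\subset[N]$, expanding the determinant gives
\[
F_U(w):=\frac{\det(w-H|_U)}{\prod_{y\in U}(w-V_y)}=\sum_{\mathcal C}(-1)^{\#\mathcal C}\prod_{e\in\mathcal C}\xi_e\prod_{y\in\mathcal C}\frac1{w-V_y}.
\]
The sum runs over families of vertex-disjoint directed cycles of $\G$ in $U$, including the empty family, and $\#\mathcal C$ is the number of cycles. Write $F=F_{[N]}$ and $F_x=F_{[N]\setminus\{x\}}$. Then
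\begin{equation}\label{eq:Cx}
(w-V_x)F=(w-V_x)F_x+P_x,
\end{equation}
where $P_x$ is the sum over families containing $x$, with the factor at $x$ omitted.

Let $\phi(w)$ be column $x$ of the adjugate of $w-H$, divided by $\prod_{y\ne x}(w-V_y)$. Then
\begin{equation}\label{eq:phi}
(w-H)\phi=(w-V_x)Fe_x,\qquad \phi_y=\sum_{\gamma}F_{[N]\setminus\gamma}\prod_{e\in\gamma}\xi_e\prod_{z\in\gamma\setminus\{x\}}\frac1{w-V_z},
\end{equation}
where $\gamma$ runs over self-avoiding directed paths from $y$ to $x$. In particular $\phi_x=F_x$. Define $\phi'$ in the same way from row $x$. None of $P_x,\phi,\phi'$ depends on $V_x$.

\begin{lemma}[Upper bounds]\label{lem:mom}
Let $0<p\le2$. Suppose that the weights are independent and centred, or that $p\le1$. Let $\theta=dM_p(w)<\infty$.
\begin{enumerate}
\item $\E|F(w)|^p\le2(N+1)\exp(N(\log_+\theta)^2)$.
\item If $\theta\le\theta_0<1$, there are $c,C$ depending only on $\theta_0$ and $d$ such that $\E|F(w)|^p\le C$ and
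\[
\E\,\Xi_x(w)\le C,\qquad \Xi_x:=N|P_x|^p+\sum_y\ee^{c\dist(x,y)}(|\phi_y|^p+|\phi'_y|^p).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each of $F,P_x,\phi_y,\phi'_y$ is a sum of terms indexed by distinct edge sets. Given $(\G,V)$, its $p$th absolute moment is at most the sum of the $p$th powers of the moduli of its terms. For $p\le1$ this is subadditivity. For centred weights it follows from the orthogonality of the terms, Jensen's inequality and $p/2\le1$.

The expected number of cycle families with $n$ edges is
\[
\frac{(N)_nd^{2n}}{(dN)_n}=d^n\prod_{i<n}\frac{dN-di}{dN-i}\le d^n\ee^{-n(n-1)/(4N)}.
\]
Each family involves $n$ distinct potentials. Hence $\E|F|^p\le\sum_{n\le N}\theta^n\ee^{-n(n-1)/(4N)}$, which gives both bounds on $F$. By symmetry, requiring the family to contain $x$ multiplies the count by $n/N$. So $N\E|P_x|^p\le d\sum_nn\theta^{n-1}$.

Likewise, the expected number of paths with $j$ edges ending at $x$, together with a disjoint cycle family with $n$ edges, is at most $d^{j+n}$. The same holds for paths starting at $x$. The sum over $y$ thus has expectation at most $2\sum_{j,n}\ee^{cj}\theta^{j+n}$, which is bounded if $\ee^c\theta_0<1$.
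\end{proof}

\begin{lemma}[Lower bound]\label{lem:lower}
Assume \eqref{eq:holder} and the hypotheses of Lemma \ref{lem:mom}(b), with $w$ in a bounded set. For each $\eps>0$ there is $\delta>0$ such that $\P(|F_U(w)|<\delta)\le\eps$, uniformly in $N$, $U$ and $w$.
\end{lemma}

\begin{proof}
Let $X$ be the set of vertices of $U$ on directed cycles of length at most $n$. The preceding proof gives $\E|F_{U\setminus X}-1|^p\le\theta_0^n/(1-\theta_0)$. Fix $n$ so that $|F_{U\setminus X}|\ge1/2$ with probability at least $1-\eps/3$. Since $\E|X|\le\sum_{j\le n}d^j$, we can fix $n'$ with $\P(|X|>n')\le\eps/3$.

Condition on $\G$ and the weights, and restore the vertices of $X$ one at a time. Restoring $y$ multiplies a nonzero value of $F$ by $(w-V_y-\Sigma)/(w-V_y)$, where $\Sigma$ depends only on the potentials already present. By \eqref{eq:holder}, this factor has modulus below $\delta'$ with conditional probability at most $C(\delta')^\kappa$. Choose $\delta'<1$ with $Cn'(\delta')^\kappa\le\eps/3$, and take $\delta=(\delta')^{n'}/2$.
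\end{proof}

\section{Proofs of main results}

\subsection{Delocalization -- Proof of Theorem \ref{thm:deloc}}\label{sec:pfdeloc}

Take $\eta=\eta_*$ and an $\eta_*$-net in $\cK$ with $O(N^2)$ points. Let $\Omega$ be the event that, for every $w$ in the net, every state of $\G_k$ satisfies $\|u\|_\infty^2\le(\log N)^C\cE$. By Theorem \ref{thm:res} and Lemma \ref{lem:geom}(a), $\P(\Omega)=1-o(1)$. Hence $\P(\Omega\mid\G,V)>1/2$ with probability $1-o(1)$.

Fix such a pair $(\G,V)$, so that only the deleted edges are random. Let $Hu=\lambda u$ with $\|u\|=1$ and $\lambda\in\cK$. Choose $w$ in the net with $|\lambda-w|\le\eta_*$. Put $z_s=\xi_{st}u_{x(t)}$ for all edges $(s,t)$ of $\G$, including the deleted ones. This defines a state of $\G_k$ with $\rho=(\lambda-w)u$, so
\[
\cE\le2\eta_*+2\sum_{(s,t)\text{ deleted}}|u_{x(t)}|^2 .
\]
The last sum has expectation $k/N$. It is therefore at most $2k/N\le\eta_*$ with probability at least $1/2$. For some choice of deleted edges both this bound and $\Omega$ hold. Thus $\|u\|_\infty^2\le4(\log N)^C\eta_*$. This applies to every right eigenvector with eigenvalue in $\cK$, and reversal gives the left eigenvectors. \qed

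\subsection{Localization -- Proof of Theorem \ref{thm:loc}}\label{sec:pfloc}

By a finite covering and a partition of unity, we may work in a bounded open set $O$ on which $dM_p\le\theta_0<1$ for a single $p<\kappa$. For smooth compactly supported $f$,
\begin{equation}\label{eq:girko}
\sum_\lambda f(\lambda)-\sum_xf(V_x)=\frac1{2\pi}\int\Delta f(w)\log|F(w)|\,\mathrm d^2w .
\end{equation}
By Lemmas \ref{lem:mom} and \ref{lem:lower}, $N^{-1}\log|F(w)|\to0$ in probability for each $w\in O$. This function is a difference of logarithmic potentials of probability measures on a fixed disc, so it is deterministically bounded in $L^2(O)$. Uniform integrability, used as in \cite{TV}, shows that \eqref{eq:girko} is $o(N)$ in $L^1(\P)$ when $f$ is supported in $O$. The law of large numbers and uniform approximation give (a).

For (b), let $\cK\subset O$ and take such an $f$ with $\mathbf 1_\cK\le f\le1$. Decrease the constant $c$ of Lemma \ref{lem:mom} so that $1/\kappa+3c\le1/p$, and put
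\[
\delta_1=N^{-1/\kappa-c},\qquad \delta_2=N^{-1/\kappa-2c}.
\]
Condition on $V_x=v\in\operatorname{supp}f$. By \eqref{eq:holder}, with probability $1-O(N^{-c\kappa})$ no other $V_y$ lies within $2\delta_1$ of $v$. On this event, $\Xi_x$ is subharmonic for $|w-v|<2\delta_1$. Its supremum over $|w-v|\le\delta_1$ is then at most four times its average over the larger disc. By Lemmas \ref{lem:mom} and \ref{lem:lower}, with probability at least $1-\eps/2$ this event holds and
\begin{equation}\label{eq:goodx}
\sup_{|w-v|\le\delta_1}\Xi_x(w)\le C_\eps,\qquad |F_x(v)|\ge2/C_\eps .
\end{equation}
Call $x$ \emph{regular} in this case.

For regular $x$, Cauchy's estimate gives $F_x(w)=F_x(v)+O(N^{-c})$ for $|w-v|\le\delta_2$. So $|F_x|\ge1/C_\eps$ on this disc, while $P_x=O(N^{-1/p})=o(\delta_2)$. By Rouch\'e's theorem, \eqref{eq:Cx} has exactly one zero $\lambda_x$ in the disc. It is an algebraically simple eigenvalue of $H$. By \eqref{eq:phi}, its eigenvectors are $\phi(\lambda_x)$ and $\phi'(\lambda_x)$. Since $p\le2$, \eqref{eq:goodx} shows that $\lambda_x$ is $(c,C)$-localized.

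The discs of different regular vertices are disjoint, so the $\lambda_x$ are distinct. Also $f(\lambda_x)=f(V_x)+o(1)$. By \eqref{eq:girko}, the expected sum of $f$ over all other eigenvalues is at most $\eps N/2+o(N)$. \qed

\subsection{Proofs of Theorem \ref{thm:count} and Corollary \ref{cor:disc}}\label{sec:pfcount}

\begin{proof}[Proof of Theorem \ref{thm:count}]
As a polynomial in the weights, $F$ has constant term one. Subharmonicity in each weight gives $\E\log|F(w)|\ge0$. Suppose that $1<\Phi(w)\le2$, and let $p$ attain the minimum in \eqref{eq:Phi}. Since $\cD$ and $\operatorname{supp}\mu$ are bounded, $2\ge dM_p(w)\ge3C^{-p}$. So $p$ is bounded away from zero. Jensen's inequality and Lemma \ref{lem:mom}(a) give, uniformly in such $w$,
\[
0\le N^{-1}\E\log|F(w)|\le C(\log\Phi(w))^2+o(1).
\]
Choose a smooth $f_\delta$ with $\mathbf 1_{\cD_{3\delta}}\le f_\delta\le\mathbf 1_{\cD_\delta}$ and $|\Delta f_\delta|\le C\delta^{-2}$. On the support of $\Delta f_\delta$ we have $0<\log\Phi\le C\delta$. For small $\delta$, \eqref{eq:girko} therefore yields
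\[
\Big|N^{-1}\E\sum_\lambda f_\delta(\lambda)-\int f_\delta\,\mathrm d\mu\Big|\le C\operatorname{Leb}(\cD\setminus\cD_{3\delta})+o(1).
\]
The claim follows because $\cD_\delta\uparrow\cD$ as $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
For $p<2$ we have $M_p(0)=2W^{-p}/(2-p)$. Thus $\Phi(0)=d$ for $W\le\sqrt\ee$, and otherwise $\Phi(0)=2\ee d\,W^{-2}\log W$, which decreases in $W$.

For $p>0$, the function $M_p$ is radial and strictly decreasing in $|w|$ wherever it is finite. The function $\Phi=d\inf_{p<2}M_p$ is upper as well as lower semicontinuous. It is therefore continuous and radially nonincreasing, and strictly so where $\Phi<d$. This gives the form of $\cD$ and $\cL$. At $W=W_c$, each $w\ne0$ has $dM_p(w)<1$ for some $p<2$. This persists for nearby $W$, so $R\to0$.

If $R\ne W$, let $p$ be a minimizer on the circle $|w|=R$. Then $M_p$ is smooth near this circle, and $\Phi\le dM_p$ verifies the hypothesis of Theorem \ref{thm:count}.
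\end{proof}

\section{Proofs of preliminaries}\label{sec:pfprelim}

\subsection{Proofs of the statements in Section \ref{sec:clean}}\label{sec:pfclean}

\begin{proof}[Proof of Lemma \ref{lem:geom}]
In this proof cycles are unoriented, and loops and double edges count as cycles. The \emph{ball} of $x$ is the subgraph of $\G$ induced by the vertices within distance $2\ell_*+1$. It has $O(r)$ edges.

(a) Explore the ball edge by edge. Each edge closes a cycle with conditional probability $O(r/N)$, and any $j$ given edges are deleted with probability at most $(k/N)^j$. So the number of independent cycles plus the number of deleted edges in the ball exceeds one with probability $O((rk/N)^2)$. With probability $1-o(1)$ this happens for no $x$. A single cycle or deleted edge is reached through at most two stubs at $x$. Since $d\ge3$, the partner of some in-stub at $x$ is $\ell_*$-clean.

(b) A stub $s$ is $\ell_*$-clean if the ball of $x(s)$ is a tree with no deleted edge, apart from possibly the edge containing $s$. A ball which is not a tree contains a cycle of length at most $l=4\ell_*+3$. For $n=8r^3$ and large $N$, the expected number of sets of $n$ vertex-disjoint such cycles is at most
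\[
\frac1{n!}\Big(\sum_{j\le l}(3d)^j\Big)^n\le\frac{r^{3n}}{n!}\le(\ee/8)^n .
\]
So with very high probability some set of at most $nl$ vertices meets all such cycles. Then at most $O(nlr)\le r^5$ balls are not trees. As $O(kr)$ balls contain a deleted edge, the first bound follows.

Given such a $\G$, choose the deleted edges one at a time. Call a choice bad if the ball of one of its endpoints is not a tree, or if it lies within distance $2\ell_*+1$ of an earlier choice. This has conditional probability at most $N^{-1/2}$. So there are more than $\log N$ bad choices with probability at most $(kN^{-1/2})^{\log N}$. Each free stub which is not $\ell_*$-clean has a bad choice in its ball. With very high probability there are thus $O(r\log N)\le r^2$ of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tail}]
We condition on $\cF_X$. In this proof, $Q$ and $g$ refer to $\G_k\setminus X$, which has at least $k$ free stubs of each type. Index the slots $s_i$ by their partners $i$ at $X$, and put $\q_i=Qe_{s_i}$. A state of $\G_k$ restricts to a state of $\G_k\setminus X$. Apply Lemma \ref{lem:res}(c) to this restriction. The part of $\zeta$ outside the slots has squared norm at most $\cE_s$, and $\|Q\|\le2$. Hence
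\begin{equation}\label{eq:slots}
\Big\|\sum_i\zeta_{s_i}\q_i\Big\|\le3\sqrt{\cE_s}.
\end{equation}
Let $I_0$ be the set of $i$ with $g_{s_i}\notin(c,1-c)$. For $i\notin I_0$, the diagonal entry of $Q$ gives $\|\q_i\|\ge c$.

\emph{Step 1: almost all other slots carry small values.} Condition also on $I_0$ and its slots. By the resampling property, each further slot, given any collection of the others, is uniform on a set of at least $k/2$ stubs. Put $\delta=c^2/(8r)$. For a subspace of dimension at most $r$, the squared norms of the projections of the columns of $Q$ sum to at most $4r$. So at most $4r/\delta^2$ columns have a projection of norm at least $\delta$.

A \emph{chain of length $n$} is a sequence $j_1,i_1,\dots,j_n,i_n$ of distinct indices outside $I_0$ such that each $\q_{i_m}$ has a projection of norm at least $\delta$ on the span of the vectors indexed by $I_0\cup\{j_1,i_1,\dots,j_m\}$. For $n=2^{\ell-2}$, such a chain exists with probability at most
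\[
\Big(r^2\cdot\frac{8r}{k\delta^2}\Big)^n=\Big(\frac{512}{c^4r^2}\Big)^n\le\exp(-2^\ell).
\]
Suppose there is none. Let $I_1$ be the index set of a longest chain, so $|I_1|\le2n-2$. Let $\mathcal W$ be the span of the vectors indexed by $I_0\cup I_1$, and let $J$ contain the remaining indices. If $|J|=1$, move its element to $I_1$.

Otherwise, for distinct $i,j\in J$, maximality shows that the projection of $\q_i$ on $\mathcal W+\C\q_j$ has norm less than $\delta$. The projections $\q_i'$ onto $\mathcal W^\perp$ therefore satisfy $\|\q_i'\|^2\ge c^2-\delta^2$ and $|\langle\q_i',\q_j'\rangle|\le2\delta$. Their Gram matrix is at least $c^2-\delta^2-2r\delta\ge c^2/2$. In either case, \eqref{eq:slots} shows that for all states
\begin{equation}\label{eq:small}
|z_{s_i}|^2\le18c^{-2}\cE_s\quad\text{for }i\notin I_0\cup I_1,\qquad\text{where }|I_1|\le2^{\ell-1}.
\end{equation}

\emph{Step 2: a large value spreads.} If $R_s>m_\ell$, some state has $|z_s|^2>m_\ell\cE_s$. Call a stub $s'$ of generation $j$ \emph{large} if $|z_{s'}|\ge\Lambda^{-j}|z_s|$. Let $j<2\ell$. A large in-stub has $d-1\ge2$ large children that are out-stubs, because all in-stubs at a vertex carry the same value. For a large out-stub $s'$ at $x$, the definition of $\rho_x$ gives
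\[
|z_{s'}|\le\Lambda\max\big\{|\rho_x|,\ |u_x|,\ |z_{s''}|:s''\ne s'\text{ an out-stub at }x\big\}.
\]
Here $|\rho_x|\le\sqrt{\cE_s}<\Lambda^{-2\ell}|z_s|$. So $s'$ has either $d$ large children that are out-stubs, or one large child that is an in-stub. Consequently every large stub of generation at most $2\ell-2$ has at least two large grandchildren.

We obtain a binary tree with $2^\ell$ large leaves in generation $2\ell$. They are slots violating the inequality in \eqref{eq:small}. Unless the exceptional event of Step 1 occurs, at least $2^{\ell-1}$ of them have their index in $I_0$. There are at most $(2d)^{4\cdot2^\ell}$ such trees, and each has $2^{2^\ell}$ subsets of leaves. Given $\cF_X$, a fixed set of $2^{\ell-1}$ indices lies in $I_0$ with probability at most $q^{2^{\ell-1}}$, by goodness. The union bound is $(2(2d)^4q^{1/2})^{2^\ell}=\exp(-2^\ell)$.
\end{proof}

\subsection{Proof of the statement in Section \ref{sec:rde}}\label{sec:pfrde}

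The key is to exclude limits supported on $\{0,\infty\}$. Their masses obey equations of the type familiar from the rank of sparse graphs \cite{BLS}. The instability in Case 1 below is related to the fixed point theory of the smoothing transformation \cite{DL}.

\begin{lemma}[Degenerate limits]\label{lem:freeze}
Consider a sequence of solutions with $w_n\in\cK$, $w_n\to w$ and $\eta_1,\eta_2\to0$. Suppose that the laws of $\alpha$ and $\beta$ converge on $[0,\infty]$ to laws on $\{0,\infty\}$, with masses $x$ and $y$ at zero. Then $(x,y)=(1,0)$ or $(0,1)$.
\end{lemma}

\begin{proof}
Since $w$ is not an atom, the limit of $\omega$ lies in $(0,\infty)$ almost surely. Passing to the limit in \eqref{eq:rde} gives
\[
1-x=y^{d-1}(1-x^d),\qquad 1-y=x^{d-1}(1-y^d).
\]
If $x=1$ then $y\in\{0,1\}$, and vice versa. If $x,y<1$, then $y^{d-1}\sum_{j=0}^{d-1}x^j=1=x^{d-1}\sum_{j=0}^{d-1}y^j$. Comparing terms forces $x=y=x_*$, where $x_*\in(0,1)$ is the unique root of $\sum_{j=d-1}^{2d-2}x^j=1$. Two cases remain to be excluded.

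\emph{Case 1: $x=y=1$.} Let $Z=(|V_1-w|^2+\eps)^{-1}$. As $\eps\downarrow0$, the continuous function $\sigma\mapsto d\,\E Z^\sigma$ increases to $dM_{2\sigma}(w)>1$ on $[0,1]$. By compactness, we can fix $\eps$ with $d\min_{[0,1]}\E Z^\sigma>1$. By Lemma \ref{lem:ld}, we can then fix $m$ such that
\[
d^m\,\E\min\{1,Z_1\cdots Z_m\}\ge8
\]
for independent copies $Z_i$. For large $n$ we have $\omega\le1/Z$.

Iterate the first equation in \eqref{eq:rde} on the $d$-ary tree of depth $m$. The leaves carry independent copies of $\alpha$. Each inner vertex has its own potential and its own $d-1$ copies of $\beta$. The value $\alpha_\varnothing$ at the root has the law of $\alpha$. For a leaf $v$, let $Z^{(v)}$ be the product of the variables $Z$ over its $m$ ancestors, and let $\Sigma=\sum_vZ^{(v)}\alpha_v$.

Let $\mathcal A$ be the event that $\eta_1+\sum_{i<d}\beta_i\le\delta$ at every inner vertex. It is independent of $\Sigma$, and its probability tends to one. The function $t\mapsto t/(1+\gamma t)$ is subadditive. Induction on the height therefore gives, on $\mathcal A$,
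\[
1/\alpha_\varnothing\le1/\Sigma+\gamma_m,\qquad\text{where }\gamma_0=0,\quad\gamma_{j+1}=\delta+(\Lambda^2+\eps)\gamma_j .
\]
Fix $\delta$ so that $\gamma_m\le1$. Then $\min\{1,\alpha_\varnothing\}\ge\frac12\min\{1,\Sigma\}$ on $\mathcal A$. With $t_v=\min\{1,Z^{(v)}\}\min\{1,\alpha_v\}$ we have
\[
\min\{1,\Sigma\}\ge1-\prod_v(1-t_v)\ge\sum_vt_v-\sum_{v\ne v'}t_vt_{v'}.
\]
Thus $\vartheta=\E\min\{1,\alpha\}$ satisfies $\vartheta\ge\frac12\P(\mathcal A)(8\vartheta-d^{2m}\vartheta^2)$. This is impossible, since $\vartheta>0$ and $\vartheta\to0$.

\emph{Case 2: $x=y=x_*$.} Let $\psi(t)=t/(1+t)^2=\psi(1/t)$, and define
\[
f_1(\tau)=\E\psi(\ee^{-\tau}\alpha),\qquad f_2(\tau)=\E\psi(\ee^\tau\beta),\qquad h=(d-1)\frac{1-x_*}{x_*},\qquad h'=dx_*^{2d-2}.
\]
Both functions are positive. Fix $R>0$. Multiply the first equation in \eqref{eq:rde} by $\ee^\tau$, and apply Lemma \ref{lem:psi} to the summands $\ee^\tau\beta_i$ and $\ee^\tau\omega/T$. Each summand is independent of the event that the sum of the others is at most $\delta$. For $\ee^\tau\beta_i$, the probability of this event tends to $x_*^{d-2}(1-x_*^d)=h/(d-1)$. For the last summand it tends to $x_*^{d-1}$.

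Next apply Lemma \ref{lem:psi} to $\psi(\ee^\tau\omega/T)=\psi(\ee^{-\tau}T/\omega)$, conditionally on $\omega$. The summands are now $\ee^{-\tau}\alpha_i/\omega$, and each of the $d$ events has probability tending to $x_*^{d-1}$. Since $\delta$ is arbitrary, we obtain, uniformly for bounded $\tau$,
\begin{align*}
(1+o(1))f_1(\tau)&\ge hf_2(\tau)+h'\,\E\big[f_1(\tau+\log\omega)\mathbf 1(|\log\omega|\le R)\big],\\
(1+o(1))f_2(\tau)&\ge hf_1(\tau)+h'\,\E\big[f_2(\tau-\log\omega)\mathbf 1(|\log\omega|\le R)\big].
\end{align*}
The second line follows in the same way from the second equation in \eqref{eq:rde}.

Let $J_i=\int_{-R}^Rf_i$. On $[-2R,2R]$, each $f_i$ is at least $h-o(1)$ times the other. For $|l|\le R$, the translates of $[-R,R]$ by $l$ and $-l$ cover $[-R,R]$. Hence
\[
\int_{-R}^R\big(f_1(\tau+l)+f_2(\tau-l)\big)\mathrm d\tau\ge(\min\{1,h\}-o(1))\max\{J_1,J_2\}.
\]
Add the two inequalities, integrate over $[-R,R]$ and divide by $J_1+J_2$. Letting $n\to\infty$ and then $R\to\infty$ gives
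\begin{equation}\label{eq:contra}
1\ge h+\tfrac12h'\min\{1,h\}.
\end{equation}
For $d\ge4$, the sum defining $x_*$ takes at $1-1/d$ the value
\[
d(1-1/d)^{d-1}\big(1-(1-1/d)^d\big)\ge\tfrac{27}{16}(1-\ee^{-1})>1 .
\]
So $x_*<1-1/d$ and $h>1$. For $d=3$ we have $0.68<x_*<0.69$, so $h>0.89$ and $h'>0.64$. In both cases \eqref{eq:contra} fails.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tight}]
Take balanced solutions $(\alpha_n,\beta_n)$ with $w_n\to w$ and $\eta_1=\eta_2=\eta^{(n)}\to\eta$, whose laws converge on $[0,\infty]$ to those of $\alpha$ and $\beta$. We must show that the limits have no mass at $0$ or $\infty$. If $\eta>0$, then \eqref{eq:rde} gives deterministic upper and lower bounds. So let $\eta=0$.

Let $t_n\to0$ sufficiently slowly. Then $\eta^{(n)}/t_n\to0$, and the laws of $\alpha_n/t_n$ and $t_n\beta_n$ converge to laws on $\{0,\infty\}$, with masses $\P(\alpha=0)$ and $\P(\beta<\infty)$ at zero. By Lemma \ref{lem:freeze}, either $\alpha>0$ and $\beta<\infty$ almost surely, or $\alpha=0$ and $\beta=\infty$ almost surely. The same holds with $\alpha$ and $\beta$ exchanged. By symmetry, it suffices to exclude $\alpha_n\to0$, $\beta_n\to\infty$ in probability.

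In that case $b=1/(T+\omega/S)\to\infty$ in probability, so $\E b\to\infty$. Let $\pi(t)=\P(1/\beta_n>t)$. The first equation in \eqref{eq:rde} gives $\P(\alpha_n>t)\le\pi(t)^{d-1}\le\pi(t)^2$. For $t\ge1$, the right-hand side of the second equation is at most $\Lambda^2t$ if all $\alpha_i\le t$ and some $1/\beta_i\le t$. Therefore
\[
\pi(\Lambda^2t)\le(d-1)\pi(t)^2+\pi(t)^d\le d\,\pi(t)^2 .
\]
For large $n$ we have $d\,\pi(1)\le1/2$, and hence $d\,\pi(\Lambda^{2j})\le2^{-2^j}$ for all $j$. Since $a\le1/S$, we have $\P(a>t)\le\pi(t)$, so $\E a$ stays bounded. This contradicts $\E a=\E b$.
\end{proof}

\appendix
\section{Appendix}

The first lemma is a form of Cram\'er's lower bound.

\begin{lemma}\label{lem:ld}
Let $Z_i$ be i.i.d.\ and bounded away from $0$ and $\infty$. Then, as $m\to\infty$,
\[
\E\min\{1,Z_1\cdots Z_m\}\ge\ee^{-o(m)}\Big(\min_{0\le\sigma\le1}\E Z_1^\sigma\Big)^m .
\]
\end{lemma}

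\begin{proof}
Let $\sigma$ be a minimizer and let $Y=\sum_i\log Z_i$. Tilt the law of each $Z_i$ by $Z_i^\sigma$. The left-hand side equals $(\E Z_1^\sigma)^m$ times the tilted expectation of $\exp\min\{-\sigma Y,(1-\sigma)Y\}$. The tilted mean of $\log Z_1$ is zero if $0<\sigma<1$, nonnegative if $\sigma=0$, and nonpositive if $\sigma=1$. In each case the exponent is $o(m)$ in probability, by the law of large numbers.
\end{proof}

\begin{lemma}\label{lem:psi}
Let $\psi(t)=t/(1+t)^2$, $\delta>0$ and $t=t_0+\dots+t_j$ with $t_i\ge0$. Then
\[
\psi(t)\ge(1+2\delta)^{-2}\sum_{i=1}^j\psi(t_i)\mathbf 1(t-t_i\le\delta).
\]
\end{lemma}

\begin{proof}
If exactly one indicator is nonzero, then $\psi(t)\ge t_i/(1+t_i+\delta)^2\ge(1+\delta)^{-2}\psi(t_i)$. If at least two are nonzero, then $t\le2\delta$, and $\psi(t)\ge(1+2\delta)^{-2}\sum_it_i$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AAT} R. Abou-Chacra, P. W. Anderson, D. J. Thouless, A selfconsistent theory of localization, J. Phys. C 6 (1973).
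\bibitem{AD} A. Adhikari, A. Dembo, Spectral measure for uniform $d$-regular digraphs, arXiv:2310.14132.
\bibitem{AL} A. Aggarwal, P. Lopatto, Mobility edge for the Anderson model on the Bethe lattice, arXiv:2503.08949.
\bibitem{AM} M. Aizenman, S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Comm. Math. Phys. 157 (1993).
\bibitem{AW} M. Aizenman, S. Warzel, Resonant delocalization for random Schr\"odinger operators on tree graphs, J. Eur. Math. Soc. 15 (2013).
\bibitem{AEK} J. Alt, L. Erd\H os, T. Kr\"uger, Local inhomogeneous circular law, Ann. Appl. Probab. 28 (2018).
\bibitem{AT} J. Alt, S. Timhadjelt, Critical Erd\H os--R\'enyi digraph: all eigenvectors away from zero are delocalized, arXiv:2606.24887.
\bibitem{AS} N. Anantharaman, M. Sabri, Quantum ergodicity for the Anderson model on regular graphs, J. Math. Phys. 58 (2017).
\bibitem{And} P. W. Anderson, Absence of diffusion in certain random lattices, Phys. Rev. 109 (1958).
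\bibitem{Bap} V. Bapst, The large connectivity limit of the Anderson model on tree graphs, J. Math. Phys. 55 (2014).
\bibitem{BHY} R. Bauerschmidt, J. Huang, H.-T. Yau, Local Kesten--McKay law for random regular graphs, Comm. Math. Phys. 369 (2019).
\bibitem{BCG} C. Bordenave, D. Chafa\"\i, D. Garc\'ia-Zelada, Convergence of the spectral radius of a random matrix through its characteristic polynomial, Probab. Theory Related Fields 182 (2022).
\bibitem{BLS} C. Bordenave, M. Lelarge, J. Salez, The rank of diluted random graphs, Ann. Probab. 39 (2011).
\bibitem{Cos} S. Coste, Sparse matrices: convergence of the characteristic polynomial seen from infinity, arXiv:2106.00593.
\bibitem{CLZ} S. Coste, G. Lambert, Y. Zhu, The characteristic polynomial of sums of random permutations and regular digraphs, arXiv:2204.00524.
\bibitem{DS} B. Derrida, H. Spohn, Polymers on disordered trees, spin glasses, and traveling waves, J. Stat. Phys. 51 (1988).
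\bibitem{DL} R. Durrett, T. M. Liggett, Fixed points of the smoothing transformation, Z. Wahrsch. Verw. Gebiete 64 (1983).
\bibitem{FZ} J. Feinberg, A. Zee, Non-Hermitian localization and delocalization, Phys. Rev. E 59 (1999).
\bibitem{Gir} V. L. Girko, Circular law, Theory Probab. Appl. 29 (1985).
\bibitem{GK} I. Ya. Goldsheid, B. A. Khoruzhenko, Distribution of eigenvalues in non-Hermitian Anderson models, Phys. Rev. Lett. 80 (1998).
\bibitem{HN} N. Hatano, D. R. Nelson, Localization transitions in non-Hermitian quantum mechanics, Phys. Rev. Lett. 77 (1996).
\bibitem{HH} Y. He, J. Huang, The oriented Kesten--McKay law for random regular digraphs, arXiv:2609.05297.
\bibitem{HK} J. Henheik, A. Knowles, Bernoulli flow for Erd\H os--R\'enyi graphs, arXiv:2609.15566.
\bibitem{HS} Y. Huang, B. I. Shklovskii, Anderson transition in three-dimensional systems with non-Hermitian disorder, Phys. Rev. B 101 (2020).
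\bibitem{Kle} A. Klein, Extended states in the Anderson model on the Bethe lattice, Adv. Math. 133 (1998).
\bibitem{KTO} D. Kochergin, V. Tiselko, A. Onuchin, Localization transition in non-Hermitian systems depending on reciprocity and hopping asymmetry, arXiv:2310.03412.
\bibitem{KS} T. Kottos, U. Smilansky, Chaotic scattering on graphs, Phys. Rev. Lett. 85 (2000).
\bibitem{LL} S. Liu, P. Lopatto, Mobility edge for the Anderson model on random regular graphs, arXiv:2603.14230.
\bibitem{MN} F. L. Metz, I. Neri, Localization and universality of eigenvectors in directed random graphs, Phys. Rev. Lett. 126 (2021).
\bibitem{MNR} F. L. Metz, I. Neri, T. Rogers, Spectral theory of sparse non-Hermitian random matrices, J. Phys. A 52 (2019).
\bibitem{NM} I. Neri, F. L. Metz, Linear stability analysis of large dynamical systems on random directed graphs, Phys. Rev. Research 2 (2020).
\bibitem{OAI} OpenAI, Fixed-energy universality for weak Anderson disorder on random regular graphs, preprint (2026), github.com/openai/math.
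\bibitem{RP} T. Rogers, I. P\'erez Castillo, Cavity approach to the spectral density of non-Hermitian sparse matrices, Phys. Rev. E 79 (2009).
\bibitem{RV} M. Rudelson, R. Vershynin, Delocalization of eigenvectors of random matrices with independent entries, Duke Math. J. 164 (2015).
\bibitem{TV} T. Tao, V. Vu, Random matrices: universality of ESDs and the circular law (with an appendix by M. Krishnapur), Ann. Probab. 38 (2010).
\end{thebibliography}
\end{document}
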